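\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\ecal}{\mathcal E}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\Ai}{Ai}
\DeclareMathOperator{\supp}{supp}

\newtheorem{theo}{{\sc Theorem}}[section]
\newtheorem{prop}[theo]{{\sc Proposition}}
\newtheorem{lem}[theo]{{\sc Lemma}}
\newtheorem{defin}[theo]{{\sc Definition}}

\begin{document}

\title{Airy scaling and the sharp Ehrenfest time in Egorov's theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how long the quantum evolution of an observable stays close, in
operator norm, to the Weyl quantization of its classical evolution. For every
Hamiltonian of at most quadratic growth, the two agree up to time
$c|\log\hbar|$ whenever $c<2/(3\lambda)$, where $\lambda$ is the maximal
expansion rate of the flow. The standard range is $c<1/(2\lambda)$. The number
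$2/3$ is optimal in every dimension, and it is the exact constant for every
one-dimensional Schr\"odinger operator with confined classical motion, whether
autonomous or periodically driven. The main tools are a family of phase space
norms adapted to the flow and the fold of the chord midpoint map along an
unstable manifold. The fold produces Airy fringes of width $\hbar^{2/3}$, which
the classical dynamics magnifies to unit size.
\end{abstract}

\maketitle

The subject of this article is the long time evolution of quantum observables
under a real Hamiltonian $H(t,z)$, $z=(x,\xi)\in\R^{2d}$. We assume that $H$ is
smooth, that it is $1$-periodic in $t$ (for instance independent of $t$), and that
\begin{equation}\label{SUBQ}
\sup_{t,z}|\partial_z^\alpha H(t,z)|<\infty\qquad\text{for all }|\alpha|\ge2 .
\end{equation}
The principal examples are the Schr\"odinger Hamiltonians
\begin{equation}\label{SCH}
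H(t,x,\xi)=\tfrac12|\xi|^2+V(t,x).
\end{equation}
Let $\Phi_{t,s}$ be the Hamiltonian flow from time $s$ to time $t$, and put
$\Phi_t=\Phi_{t,0}$. Let
\[
\Op(a)u(x)=(2\pi\hbar)^{-d}\iint e^{\frac i\hbar(x-y)\cdot\xi}\,
a\Big(\frac{x+y}2,\xi\Big)u(y)\,dy\,d\xi
\]
be the Weyl quantization. The propagator $U(t)$ is defined by
$i\hbar\,\partial_tU=\Op(H(t))U$ and $U(0)=I$. Under \eqref{SUBQ} it is unitary
and preserves the Schwartz space (see \cite{R10}). For $a\in C_0^\infty(\R^{2d})$ we
compare the quantum and classical evolutions of $a$ through
\begin{equation}\label{ERR}
\ecal_\hbar(a,t)=\big\|U(t)\Op(a)U(t)^*-\Op(a_t)\big\|_{L^2\to L^2},
\qquad a_t=a\circ\Phi_t^{-1}.
\end{equation}
For autonomous $H$, the Heisenberg form of this quantity is obtained by changing
$H$ to $-H$.

Egorov's theorem says that $\ecal_\hbar(a,t)=O(\hbar^2)$ for fixed $t$. The
\emph{Ehrenfest time} is the time at which the approximation is lost. It is
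governed by the maximal expansion rate
\[
\lambda(K)=\lim_{n\to\infty}\frac1n\log\max_{z\in K}\|d\Phi_n(z)\|
\]
of a compact set $K$ with $\Phi_1(K)=K$. Validity on logarithmic time scales was
proved by Bambusi, Graffi and Paul \cite{BGP} and by Bouzouina and Robert
\cite{BR}. In the form now in general use \cite{AN,DG}, \cite[Chapter 11]{Zw},
the error tends to zero for $t\le c|\log\hbar|$ with $c<1/(2\lambda)$. This is
the range in which $a_t$ belongs to a symbol class $S_\delta$ with $\delta<1/2$.
Bouzouina and Robert also showed that the remainder after sufficiently many terms
of the semiclassical expansion stays small for $c<2/(3\Gamma)$, where $\Gamma$
bounds the Hessian of $H$; see also \cite{BD}. That estimate does not by itself
bound \eqref{ERR}, because the intermediate terms then lie outside the range of
the Calder\'on--Vaillancourt theorem. Nor does it say whether the approximation
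ever fails. The purpose of this article is to find the best constant $c$.

Our starting point is the article of Hanin and Zelditch \cite{HZ}, which gives a
rigorous account of the Airy asymptotics of spectral Wigner functions found by
Berry \cite{Ber} and others. A Wigner function records the midpoints of chords.
The midpoint map folds along a curved energy surface, and the phase, which is the
symplectic area between an arc and its chord, has a cubic normal form there. The
outcome is an Airy profile of width $\hbar^{2/3}$. We apply this mechanism to
unstable manifolds in place of energy surfaces. The level sets of $a_t$ line up
with these manifolds at spacing $e^{-\lambda t}$, and Egorov's theorem turns out
to hold until this spacing reaches the Airy width.

\begin{defin}\label{CDEF}
An open set $\Omega\subset\R^{2d}$ is \emph{confining} if every compact subset of
$\Omega$ lies in a compact set $K\subset\Omega$ with $\Phi_1(K)=K$. We write
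$\lambda(\Omega)$ for the supremum of $\lambda(K)$ over such $K$. The
\emph{Ehrenfest constant} $c(\Omega)\in[0,\infty]$ is the supremum of all $c\ge0$ such that
\[
\lim_{\hbar\to0}\ \sup_{0\le t\le c|\log\hbar|}\ecal_\hbar(a,t)=0
\qquad\text{for every }a\in C_0^\infty(\Omega).
\]
\end{defin}

If $H$ is autonomous and proper, every shell $\{E_1<H<E_2\}$ is confining. For a
driven oscillator in one dimension, so is any region exhausted by discs bounded by
invariant curves. The motion inside such a region may be chaotic.

\begin{theo}\label{MAIN}
Let $H$ satisfy \eqref{SUBQ} and let $\Omega$ be confining.
\begin{enumerate}
\item[(i)] In every dimension, $c(\Omega)\ge\dfrac{2}{3\lambda(\Omega)}$.
\item[(ii)] If $d=1$ and $H$ has the form \eqref{SCH}, then
$c(\Omega)=\dfrac{2}{3\lambda(\Omega)}$.
\item[(iii)] Let $d$ be arbitrary and let $H$ be autonomous of the form \eqref{SCH}.
If $\Omega$ contains an equilibrium $(x_0,0)$ at which the lowest eigenvalue of
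$V''$ is $-\kappa^2$, with $\kappa>0$, then $c(\Omega)\le\dfrac2{3\kappa}$. In
particular equality holds in {\rm(i)} when $\kappa=\lambda(\Omega)$.
\end{enumerate}
\end{theo}

Parts (ii) and (iii) need no genericity assumption on $V$. The case
$\kappa=\lambda(\Omega)$ occurs in every dimension (Section \ref{EXAMPLE}). To our
knowledge, neither (i) for general flows nor a matching upper bound has been
proved before.

The idea that classical transport of Wigner functions fails once it creates
structure at the Airy scale is an old one in the physics literature. It goes back
to Berry and Balazs \cite{BB}; see also \cite{SB,ZP}. The rigorous result closest
to our upper bound is due to Hern\'andez, Ranard and Riedel \cite{HRR}. In a study
of decoherence thresholds, they produce a discrepancy of order one at a
logarithmic time by means of a specially designed time-dependent Hamiltonian.
Here the Hamiltonian is given, and the time is identified.

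\subsection{Egorov's theorem down to the Airy scale}
Part (i) of Theorem \ref{MAIN} follows from a quantitative estimate.

\begin{theo}\label{EGOROV}
Let $H$ satisfy \eqref{SUBQ}, let $K$ be compact with $\Phi_1(K)=K$, and let
$a\in C_0^\infty(\R^{2d})$ be supported in $K$. If $\Lambda>\lambda(K)$ and
$0<c<2/(3\Lambda)$, then there is a constant $C$ such that
\[
\ecal_\hbar(a,t)\le C\hbar^2e^{3\Lambda t}
\qquad\text{for }0<\hbar<1,\quad 0\le t\le c|\log\hbar| .
\]
\end{theo}

No hyperbolicity, invariant foliation or nondegeneracy is assumed.

\subsection{Airy fringes along an unstable manifold}
We call $\mu>1$ a \emph{dominant multiplier} of a symplectic matrix if $\mu$ is a
semisimple eigenvalue and all other eigenvalues have smaller modulus. A fixed
point with a dominant multiplier has a strong unstable manifold tangent to the
$\mu$-eigenspace (Section \ref{MANIFOLDS}). Let $\omega$ be the symplectic form.

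\begin{defin}
An immersed submanifold of $\R^{2d}$ is \emph{curved} if it contains a smooth
curve $\zeta$ with $\omega(\zeta',\zeta'')\ne0$ at some point.
\end{defin}

\begin{theo}\label{BREAK}
Let $H$ satisfy \eqref{SUBQ}, and let $N>0$ be a period of $H$ in $t$. Suppose that
$\Phi_N(z_0)=z_0$ and that $d\Phi_N(z_0)$ has a dominant multiplier
$\mu=e^{\kappa N}$, with strong unstable manifold $W$. Suppose that $\Phi_{t_0}(W)$
is curved for some $t_0\ge0$. Then there is $a\in C_0^\infty$ with $0\le a\le1$,
supported in any prescribed neighborhood of $z_0$, and there are times
\[
t_\hbar=\frac{2}{3\kappa}|\log\hbar|+O(1),
\]
such that for all small $\hbar$
\[
\inf\operatorname{spec}\Op(a_{t_\hbar})\le-0.26
\qquad\text{and}\qquad \ecal_\hbar(a,t_\hbar)\ge\tfrac14 .
\]
\end{theo}

The second inequality follows from the first, since $\Op(a)\ge-C\hbar$ by the
sharp G\aa rding inequality. Thus at time $t_\hbar$ the classical evolution has
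lost positivity, and no unitary evolution can follow it. The numerical value
comes from
\begin{equation}\label{AIRYINT}
\int_{-\infty}^{\alpha_1}\Ai(s)\,ds=-0.274\ldots,
\end{equation}
where $\alpha_1=-2.338\ldots$ is the first zero of $\Ai$. The same Airy integral
describes the quantization of the region bounded by a parabola
\cite[Chapter 4]{Le}.

\subsection{Outline of the proof of Theorem \ref{MAIN}}
A symbol which varies at scale $e^{-\lambda t}$ across a curve moves wave packets
along the curve by $\hbar e^{\lambda t}$. The midpoint of a chord of that length
misses the curve by $\hbar^2e^{2\lambda t}$. The ratio of this distance to the
scale of the symbol is $\hbar^2e^{3\lambda t}$, the quantity in Theorem \ref{EGOROV}.

In Section \ref{LOWER} we make this picture precise without reference to any
curve. We attach to each trajectory a norm whose unit ball, in the planar
hyperbolic case, is a box of length $e^{-\Lambda t/2}$ and width $e^{-\Lambda t}$.
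The symbol $a_t$ is slowly varying on these boxes, and their area exceeds $\hbar$
as long as $\hbar^2e^{3\Lambda t}<1$. This is a dynamical version of the
anisotropic metric that H\"ormander \cite{Ho} used near an energy surface. For
another treatment of Egorov's theorem with time-dependent metrics, see \cite{Pr}.

In Section \ref{UPPER} we place a Lagrangian state of length $\hbar^{1/3}$ on the
unstable manifold. Its Wigner function has Airy fringes at distance $\hbar^{2/3}$
from the manifold. We show that the backward flow spreads these fringes along the
strong stable manifold, where a fixed observable can pick out their negative part.
In Section \ref{FINAL} we show that for Schr\"odinger Hamiltonians the curvature
hypothesis follows from confinement.

\subsection{Related results and remaining cases}
Theorem \ref{BREAK} is a statement about the Weyl quantization. For the geodesic
flow of a hyperbolic manifold, Dyatlov and Zahl \cite{DZ} reach times close to
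$\lambda^{-1}|\log\hbar|$ with a different quantization, adapted to an invariant
foliation. Theorem \ref{BREAK} shows that in the presence of curvature the Weyl
quantization cannot serve for that purpose. Coherent states leave the Gaussian
regime at the earlier time $(2\lambda)^{-1}|\log\hbar|$; see \cite{DR}.

Some hypothesis on $W$ is needed in Theorem \ref{BREAK}, since $\ecal_\hbar=0$ for
quadratic Hamiltonians. For $d\ge2$, our results give equality in Theorem
\ref{MAIN}(i) whenever $\lambda(\Omega)$ is the supremum of the rates $\kappa$ of
orbits in $\Omega$ to which Theorem \ref{BREAK} applies. We do not determine
$c(\Omega)$ in the remaining cases.

\section{Background on classical mechanics}\label{BACKGROUND}

We use the conventions $\omega((x,\xi),(y,\eta))=\xi\cdot y-x\cdot\eta$ and
$J(x,\xi)=(\xi,-x)$. Then $\omega(v,Jw)=v\cdot w$, Hamilton's equations read
$\dot z=J\nabla H$, and
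$\{f,g\}=\partial_\xi f\cdot\partial_xg-\partial_xf\cdot\partial_\xi g$. By
\eqref{SUBQ}, all derivatives of positive order of $\Phi_{t,s}$ are bounded when
$|t-s|$ is bounded. A symplectic matrix $M$ satisfies $\|M^{-1}\|=\|M\|$, and $M$
and $M^{-1}$ are conjugate.

\begin{lem}\label{CUBIC}
Let $\zeta(t,s)=\Phi_t(\zeta(0,s))$ be a curve moving with the flow. Then
\[
\partial_t\,\omega(\zeta_s,\zeta_{ss})=H'''(t,\zeta)(\zeta_s,\zeta_s,\zeta_s).
\]
\end{lem}

\begin{proof}
We have $\partial_t\zeta_s=JH''\zeta_s$ and
$\partial_t\zeta_{ss}=JH''\zeta_{ss}+JH'''(\zeta_s,\zeta_s)$. The two terms
containing $H''$ cancel.
\end{proof}

In particular, the curvature hypothesis of Theorem \ref{BREAK} holds if
$H'''(v(t),v(t),v(t))$ does not vanish identically along the periodic orbit, for
some solution $v(t)$ of the linearized equations with multiplier $\mu$.

\subsection{Strong stable and unstable manifolds}\label{MANIFOLDS}
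Let $F$ be a smooth symplectic diffeomorphism of $\R^{2d}$ with $F(z_0)=z_0$, and
suppose that $L=dF(z_0)$ has a dominant multiplier $\mu$. Let $E^\pm$ be the
eigenspaces of $L$ for $\mu^{\pm1}$. They have the same dimension $k$, and
$\omega$ pairs them nondegenerately. No power $\mu^{\pm m}$ with $m\ge2$ is an
eigenvalue. By Poincar\'e's parametrization theorem (see \cite{CFL}), there are
unique smooth maps $\gamma^\pm:E^\pm\to\R^{2d}$ with
\begin{equation}\label{POINCARE}
F(\gamma^\pm(v))=\gamma^\pm(\mu^{\pm1}v),\qquad \gamma^\pm(v)=z_0+v+O(|v|^2).
\end{equation}
They are injective immersions. Their images are the strong unstable and strong
stable manifolds of $F$.

We also use Perron's theorem on difference equations (see \cite{Co}). Let $A_j$ be
invertible matrices converging to an invertible matrix $L$, and suppose that no
eigenvalue of $L$ has modulus $r$. Then the space
\begin{equation}\label{PERRON}
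E_r=\{w:\ |A_{j-1}\cdots A_0w|=O(r^j)\}
\end{equation}
has dimension equal to the number of eigenvalues of $L$ of modulus less than $r$,
counted with multiplicity.

\section{Adapted norms and the proof of Theorem \ref{EGOROV}}\label{LOWER}

Fix $\Lambda_0$ with $\lambda(K)<\Lambda_0<\Lambda$, and put
$\delta=1-\frac32\Lambda c>0$. In this section $0\le t\le c|\log\hbar|$, so that
\begin{equation}\label{RANGE}
e^{3\Lambda t/2}\le\hbar^{\delta-1},
\end{equation}
and constants do not depend on $t$ or $\hbar$. The symbol $a_t$ is supported in
$S_t=\Phi_t(K)$, and these sets are uniformly bounded.

\subsection{The norms}
For a path $y:[0,t]\to\R^{2d}$, and for $z,v\in\R^{2d}$, put
\[
\mathcal N(y)=\max_{0\le s\le t}e^{\Lambda s/2}|y(s)|,\qquad
\|v\|_z=\max_{0\le s\le t}e^{\Lambda s/2}\,|d\Phi_{s,t}(z)v| .
\]

\begin{lem}\label{NORMS}
There are $c_0,C,C_m>0$ such that the following hold for $z\in S_t$.
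\begin{enumerate}
\item[(a)] $|v|\le\|v\|_z\le Ce^{\Lambda t}|v|$.
\item[(b)] If $w\in\R^{2d}$ and $\|w-z\|_z\le c_0$, then
$\frac12\|\cdot\|_z\le\|\cdot\|_w\le2\|\cdot\|_z$.
\item[(c)] If $\ell,\ell'$ are linear forms bounded by $\|\cdot\|_z$, then
$|\{\ell,\ell'\}|\le Ce^{3\Lambda t/2}$.
\item[(d)] $|D^ma_t(z)(v_1,\dots,v_m)|\le C_m\|v_1\|_z\cdots\|v_m\|_z$ for all $m\ge0$.
\end{enumerate}
\end{lem}

\begin{proof}
Write $z(s)=\Phi_{s,t}(z)$ and $M(s,s')=d\Phi_{s,s'}(z(s'))$. Since
$z(0)\in K$ and $\Lambda_0>\lambda(K)$,
\begin{equation}\label{EXPANSION}
\|M(s,s')\|\le Ce^{\Lambda_0|s-s'|},\qquad 0\le s,s'\le t .
\end{equation}
This gives (a).

The linear forms bounded by $\|\cdot\|_z$ make up the convex hull of the forms
$v\mapsto e^{\Lambda s/2}u\cdot M(s,t)v$ with $|u|\le1$ and $0\le s\le t$. By
symplectic invariance, the Poisson bracket of two such forms, with times $s\ge s'$,
is at most
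\[
e^{\Lambda(s+s')/2}\|M(s,s')\|\le Ce^{\Lambda(3s-s')/2}\le Ce^{3\Lambda t/2}.
\]
This proves (c).

For (b) and (d), consider the equation
\begin{equation}\label{VAR}
\dot y=JH''(s,z(s))\,y+f(s).
\end{equation}
By \eqref{EXPANSION} and
$\int_s^te^{\Lambda_0(s'-s)}e^{-\Lambda s'}ds'\le Ce^{-\Lambda s}$, Duhamel's
formula shows that
\begin{equation}\label{DUH}
|f|\le|y_1|\,|y_2|\quad\Longrightarrow\quad
\mathcal N\big(y-M(\cdot,t)y(t)\big)\le C\,\mathcal N(y_1)\,\mathcal N(y_2).
\end{equation}

Let $w=z+v$ and $u(s)=\Phi_{s,t}(w)-z(s)$. Then $u$ solves \eqref{VAR} with
$|f|\le C|u|^2$, so $\mathcal N(u)\le\|v\|_z+C\mathcal N(u)^2$. Replacing $v$ by
$\theta v$ with $0\le\theta\le1$ and using continuity in $\theta$, we get
$\mathcal N(u)\le2c_0$ if $\|v\|_z\le c_0$ and $c_0$ is small. Next,
$y(s)=d\Phi_{s,t}(w)v'$ solves \eqref{VAR} with $|f|\le C|u||y|$. Hence
$\big|\|v'\|_w-\|v'\|_z\big|\le Cc_0\|v'\|_w$, and (b) follows after decreasing $c_0$.

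Finally, we claim that $y(s)=D^m\Phi_{s,t}(z)(v_1,\dots,v_m)$ satisfies
$\mathcal N(y)\le C_m\prod\|v_i\|_z$. For $m=1$ this is the definition of the norm.
For $m\ge2$, we have $y(t)=0$, and $y$ solves \eqref{VAR} with $f$ a finite sum of
terms $JD^p\nabla H(y_1,\dots,y_p)$. Here $p\ge2$, and the $y_i$ are derivatives of
lower order among which $v_1,\dots,v_m$ are distributed. The claim follows from
\eqref{DUH} by induction. Since $a_t=a\circ\Phi_{0,t}$, the chain rule gives (d).
\end{proof}

\subsection{An $L^2$ estimate}
The norms are controlled only near $S_t$, so we cannot quote the boundedness
theorem for temperate metrics. We give a direct argument.

\begin{prop}\label{BOUNDED}
Let $b$ be smooth and supported in $S_t$, and suppose that
\begin{equation}\label{SYMBOL}
|D^mb(z)(v_1,\dots,v_m)|\le B_m\|v_1\|_z\cdots\|v_m\|_z,\qquad z\in S_t,\ m\ge0 .
\end{equation}
Then $\|\Op(b)\|\le C$, where $C$ depends on the $B_m$ but not on $t$ or $\hbar$.
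\end{prop}

\begin{proof}
Let $\rho=c_0/3$. For points $z_j\in S_t$, write $\|\cdot\|_j=\|\cdot\|_{z_j}$ and
$\mathcal B_j(r)=\{w:\|w-z_j\|_j<r\}$. Choose a maximal family for which the balls
$\mathcal B_j(\rho/5)$ are disjoint. By Lemma \ref{NORMS}(b), the norms of two
intersecting balls of radius at most $c_0$ agree within a factor $4$. Hence the
balls $\mathcal B_j(\rho)$ cover $S_t$, and a comparison of volumes shows that each
$\mathcal B_j(3\rho)$ meets a bounded number of the others. By Lemma
\ref{NORMS}(a), there are $O(\hbar^{-2d})$ balls.

By John's theorem, $\|\cdot\|_j$ is equivalent to a Euclidean norm, with constants
depending only on $d$. So there are cutoffs $\theta_j$, equal to $1$ on
$\mathcal B_j(\rho)$ and supported in $\mathcal B_j(2\rho)$, whose derivatives are
uniformly bounded with respect to $\|\cdot\|_j$. Put
$b_j=b\,\theta_j\prod_{i<j}(1-\theta_i)$. Then $b=\sum b_j$, and $b_j$ satisfies
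uniform estimates \eqref{SYMBOL} on all of $\R^{2d}$ with respect to the constant
norm $\|\cdot\|_j$.

By Williamson's theorem, there are linear symplectic coordinates in which
$\|\cdot\|_j^2$ is equivalent to $\sum\sigma_i(x_i^2+\xi_i^2)$. Lemma
\ref{NORMS}(c) and \eqref{RANGE} give $\sigma_i\le C\hbar^{\delta-1}$. In these
coordinates $b_j$ therefore lies in a bounded subset of the class
\[
S_{\delta'}=\{q:\ |\partial^\alpha q|\le C_\alpha\hbar^{-\delta'|\alpha|}\},
\qquad\delta'=\tfrac12(1-\delta)<\tfrac12 .
\]
Metaplectic covariance and the Calder\'on--Vaillancourt theorem
\cite[Chapter 4]{Zw} give $\|\Op(b_j)\|\le C$.

Suppose now that $\mathcal B_i(3\rho)$ and $\mathcal B_j(3\rho)$ are disjoint. They
are open and convex, so some affine function $\ell$ is negative on the first and
positive on the second. Let $\ell_j$ be the positive multiple of $\ell$ whose
linear part has norm $1$ with respect to $\|\cdot\|_j$, and define $\ell_i$ in the
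same way. Then $\ell_j\ge\rho$ on $\supp b_j$ and $\ell_i\le-\rho$ on $\supp b_i$.
Fix a smooth function $\chi$ which vanishes on $(-\infty,0]$ and equals $1$ on
$[\rho/2,\infty)$. In the coordinates above, $1-\chi(\ell_j)$ and $b_j$ are symbols
in $S_{\delta'}$ with disjoint supports. Since
$\Op(\chi(\ell_j))=\chi(\Op(\ell_j))$, the composition formula gives
\[
\Op(b_j)=\chi(\Op(\ell_j))\Op(b_j)+O(\hbar^\infty),
\]
and likewise $\Op(b_i)=\chi(-\Op(\ell_i))\Op(b_i)+O(\hbar^\infty)$. The two
spectral cutoffs are functions of $\Op(\ell)$ with disjoint supports. Hence
$\Op(b_i)^*\Op(b_j)=O(\hbar^\infty)$, uniformly in $i$ and $j$. The same argument
applied to $\bar b_i,\bar b_j$ gives $\Op(b_i)\Op(b_j)^*=O(\hbar^\infty)$. As the
number of pieces is polynomial in $\hbar^{-1}$, the Cotlar--Stein lemma finishes
the proof.
\end{proof}

\subsection{Completion of the proof of Theorem \ref{EGOROV}}
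Define $r_t$ by
\[
\Op(r_t)=\tfrac i\hbar[\Op(H(t)),\Op(a_t)]-\Op(\{H(t),a_t\}).
\]
Since $\partial_ta_t=-\{H,a_t\}$, the derivative of $U^*\Op(a_t)U$ is
$U^*\Op(r_t)U$. Therefore
\begin{equation}\label{ERRINT}
\ecal_\hbar(a,t)\le\int_0^t\|\Op(r_s)\|\,ds .
\end{equation}
The Moyal expansion with remainder (see \cite{BR} or \cite[Chapter 4]{Zw}) gives,
for each $p\ge1$,
\[
r_t=\sum_{j=1}^p\hbar^{2j}\sum_{|\alpha|=|\beta|=2j+1}
c_{\alpha\beta}\,\partial^\alpha H\,\partial^\beta a_t+r_t^{(p)},\qquad
\|\Op(r^{(p)}_t)\|\le C_p\hbar^{2p+2}\max_{|\beta|\le2p+m_0}\|\partial^\beta a_t\|_\infty,
\]
where $m_0$ depends only on $d$. By Lemma \ref{NORMS}(a),(d) and \eqref{RANGE},
we have $\|\partial^\beta a_t\|_\infty\le C\hbar^{-2|\beta|/3}$. The choice $p=m_0$
then makes $\|\Op(r^{(p)}_t)\|=O(\hbar^2)$.

By \eqref{SUBQ} and Lemma \ref{NORMS}(a),(d), each symbol
$e^{-|\beta|\Lambda t}\,\partial^\alpha H\,\partial^\beta a_t$ in the sum satisfies
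\eqref{SYMBOL}. Proposition \ref{BOUNDED} and the inequality
$\hbar e^{\Lambda t}\le1$ now give
\[
\|\Op(r_t)\|\le C\hbar^2+C\sum_{j=1}^p\hbar^{2j}e^{(2j+1)\Lambda t}
\le C\hbar^2e^{3\Lambda t}.
\]
Inserting this in \eqref{ERRINT} proves the theorem.\qed

\section{Proof of Theorem \ref{BREAK}: the fold and Airy asymptotics}\label{UPPER}

Put $F=\Phi_{t_0+N,t_0}^{-1}$. By periodicity,
$F=\Phi_{t_0}\circ\Phi_N^{-1}\circ\Phi_{t_0}^{-1}$ and
\begin{equation}\label{REDUCE}
a_{t_0+nN}=b\circ F^n,\qquad b=a\circ\Phi_{t_0}^{-1}.
\end{equation}
In this section we write $z_0$ for the fixed point $\Phi_{t_0}(z_0)$ of $F$, and we
use the notation of Section \ref{MANIFOLDS}. The matrix $L=dF(z_0)$ has the
dominant multiplier $\mu$. The strong \emph{stable} manifold $\gamma^-(E^-)$ of $F$
is $\Phi_{t_0}(W)$, so it is curved at some point $z_1=\gamma^-(y_1)$. Let $T$ be its
tangent space at $z_1$, and let $T^\omega$ be the symplectic orthogonal of $T$. We
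work with a norm on $\R^{2d}$ for which $\|L\|=\mu$; this is possible because $\mu$
is semisimple and dominant.

\subsection{The linearized dynamics}
Put $M_j(y)=dF^j(\gamma^-(y))$.

\begin{lem}\label{LINEAR}
The manifold $\gamma^-(E^-)$ is isotropic. There are $\nu\in[\mu^{1/2},\mu)$, a
linear surjection $\Pi:\R^{2d}\to E^+$ with kernel $T^\omega$, and a Lagrangian
subspace $\mathbb L\supset T$, such that for $j\ge0$ and $y$ near $y_1$,
\begin{enumerate}
\item[(a)] $\|M_j(y)-M_j(y_1)\|\le C\mu^j|y-y_1|$;
\item[(b)] $\|M_j(y_1)-\mu^j\Pi\|\le C\nu^j$;
\item[(c)] $|M_j(y_1)w|\le C\mu^{j/2}|w|$ for $w\in\mathbb L$.
\end{enumerate}
\end{lem}

\begin{proof}
By \eqref{POINCARE},
\begin{equation}\label{TANGENT}
M_j(y)\,d\gamma^-(y)e=\mu^{-j}\,d\gamma^-(\mu^{-j}y)e,\qquad e\in E^- .
\end{equation}
Since $M_j(y)$ is symplectic, isotropy follows on letting $j\to\infty$.

The matrix $M_j(y)$ is the product of the factors
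$dF(\gamma^-(\mu^{-i}y))=L+O(\mu^{-i})$, $0\le i<j$. Any $m$ consecutive factors
therefore have a product of norm at most $C\mu^m$. The $i$-th factor changes by
$O(\mu^{-i}|y-y_1|)$ when $y$ is replaced by $y_1$, and (a) follows by telescoping.

Choose $\nu\in[\mu^{1/2},\mu)$ larger than the moduli of the other eigenvalues of
$L$. The matrices $Q_j=\mu^{-j}M_j(y_1)$ are bounded and satisfy
$Q_{j+1}=\mu^{-1}LQ_j+O(\mu^{-j})$. Decompose their values along $E^+$ and the sum
of the other generalized eigenspaces. The first component converges at rate
$\mu^{-j}$ to a map $\Pi$, and the second is $O((\nu/\mu)^j)$. This is (b). From (b)
and \eqref{TANGENT} we get
\[
\omega(w,d\gamma^-(y_1)e)=\omega(\Pi w,e),\qquad e\in E^- .
\]
Thus $\ker\Pi=T^\omega$, and $\Pi$ is onto by a count of dimensions.

For (c), choose $1<r'<r<\mu^{1/2}$ so that no eigenvalue of $L$ has modulus in
$(1,r]$. Consider the spaces \eqref{PERRON} for the products $M_j(y_1)$. By Perron's
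theorem and the symmetry of the spectrum of $L$, the spaces $E_{1/r}\subset E_{r'}$
have complementary dimensions. They are $\omega$-orthogonal because $r'/r<1$. Hence
$E_{1/r}=E_{r'}^\omega$ is isotropic, and it contains $T$ by \eqref{TANGENT}. Any
Lagrangian subspace $\mathbb L\supset E_{1/r}$ lies in $E_{r'}$ and satisfies (c).
\end{proof}

\subsection{The cubic normal form}
Choose affine symplectic coordinates $(x',x'',\xi',\xi'')$ centered at $z_1$, with
$x',\xi'\in\R^k$, such that
\[
T=\{x''=0,\ \xi=0\},\qquad\mathbb L=\{\xi=0\},\qquad T^\omega=\{\xi'=0\}.
\]
If $k=d$ the doubly primed variables are absent. Near $z_1$ the manifold
$\gamma^-(E^-)$ is a graph over $x'$. Since it is isotropic, it has the form
\begin{equation}\label{GRAPH}
\xi'=\nabla\varphi(x')+O(|x'|^3),\qquad (x'',\xi'')=O(|x'|^2),
\end{equation}
where $\varphi$ is a homogeneous cubic polynomial. A curve $\zeta$ in the manifold
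which passes through $z_1$ with velocity $(Y,0,0,0)$ has
$\omega(\zeta',\zeta'')=-6\varphi(Y)$ there. So $\varphi\ne0$ by the choice of $z_1$.
After a linear change of $x'$ and the dual change of $\xi'$, we may assume that
$\varphi(1,0,\dots,0)=4/3$.

The chord of the Lagrangian manifold $\Xi=\nabla\varphi(X)$ with endpoints over
$X\pm Y/2$ has its midpoint at $(X,\nabla\varphi(X)+\frac14\nabla\varphi(Y))$. For
$k=1$ the displacement of the midpoint is $Y^2$, which exhibits the fold. The area
between the arc and the chord is
\begin{equation}\label{AREA}
\varphi(X+Y/2)-\varphi(X-Y/2)-Y\cdot\nabla\varphi(X)=\tfrac14\varphi(Y).
\end{equation}

For $R>0$, let $f\in L^2(\R^k)$ be the unit vector proportional to
\[
\exp\big(i\varphi(X)+i\alpha_1X_1-|X|^2/2R^2\big).
\]
Its Wigner function
$W_f(X,\Xi)=(2\pi)^{-k}\int f(X+Y/2)\overline{f(X-Y/2)}e^{-iY\cdot\Xi}\,dY$ is a
Schwartz function. We need its distribution across the Lagrangian manifold,
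\[
m(P)=\int W_f(X,\nabla\varphi(X)+P)\,dX,\qquad P\in\R^k .
\]

\begin{lem}\label{NEG}
The function $m$ is real and Schwartz, and $\int_{P_1>0}m(P)\,dP<-0.27$ if $R$ is large.
\end{lem}

\begin{proof}
By \eqref{AREA},
\[
m(P)=(2\pi)^{-k}\int\exp\Big(\frac i4\varphi(Y)+i\alpha_1Y_1-iY\cdot P-\frac{|Y|^2}{4R^2}\Big)dY .
\]
Integration in $P_2,\dots,P_k$ restricts $Y$ to the first axis, where
$\frac14\varphi(Y)=\frac13Y_1^3$. The result is $(\Ai*G_R)(\alpha_1-P_1)$, where $G_R$
is the Gaussian probability density with Fourier transform $e^{-Y_1^2/4R^2}$. The
function $\mathcal A(s)=\int_{-\infty}^s\Ai$ is bounded and continuous, so
\[
\int_{P_1>0}m\,dP=(\mathcal A*G_R)(\alpha_1)\longrightarrow\mathcal A(\alpha_1)
\qquad(R\to\infty).
\]
Now use \eqref{AIRYINT}.
\end{proof}

Fix such an $R$, and put
\[
\varepsilon=\tfrac13\Big(1-\frac{\log\nu}{\log\mu}\Big)\in(0,\tfrac16].
\]
Let $g$ be a normalized Gaussian on $\R^{d-k}$. Let $\psi_\hbar$ be the unit vector
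proportional to $f(\hbar^{-1/3}x')\,g(\hbar^{-1/3-\varepsilon}x'')$, transferred to
the original coordinates by a metaplectic operator and a phase space translation.
For $Z=(X,X'',P,P'')$ put
\[
z_\hbar(Z)=\big(\hbar^{1/3}X,\ \hbar^{1/3+\varepsilon}X'',\
\hbar^{2/3}(\nabla\varphi(X)+P),\ \hbar^{2/3-\varepsilon}P''\big).
\]
Then for every $q\in C_0^\infty(\R^{2d})$ we have the exact identity
\begin{equation}\label{WIGNER}
\langle\Op(q)\psi_\hbar,\psi_\hbar\rangle
=\int q(z_\hbar(Z))\,W_f(X,\nabla\varphi(X)+P)\,W_g(X'',P'')\,dZ .
\end{equation}
The weight in this integral is integrable and does not depend on $\hbar$.

\subsection{Transport of the Airy layer}
We abbreviate $\Pi(0,0,P,0)$ to $\Pi P$. By Lemma \ref{LINEAR}, this defines an
isomorphism from $\R^k$ to $E^+$.

\begin{prop}\label{TRANSPORT}
Let $n=n(\hbar)$ be integers such that $\tau=\mu^n\hbar^{2/3}$ stays in a compact
subset of $(0,\infty)$. Then for each fixed $Z$,
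\[
F^n(z_\hbar(Z))-\gamma^+(\tau\Pi P)\longrightarrow0\qquad(\hbar\to0).
\]
\end{prop}

\begin{proof}
Constants may depend on $Z$. Put $z=z_\hbar(Z)$. Let $\gamma^-(y)$ be the point of
the graph \eqref{GRAPH} with $x'=\hbar^{1/3}X$, so that $|y-y_1|\le C\hbar^{1/3}$. By
\eqref{GRAPH}, the vector $w=z-\gamma^-(y)$ decomposes as
\[
w=\hbar^{2/3}(0,0,P,0)+w'+w''+O(\hbar),
\]
where $w'\in\mathbb L$ has size $O(\hbar^{1/3+\varepsilon})$ and
$w''\in T^\omega$ has size $O(\hbar^{2/3-\varepsilon})$. For $0\le j\le n$ set
\[
q_j=\gamma^-(\mu^{-j}y),\qquad w_j=M_j(y)w,\qquad v_j=\mu^{j-n}\tau\Pi P,\qquad
r_j=\gamma^+(v_j)-z_0-v_j .
\]
Then $|q_j-z_0|\le C\mu^{-j}$, $|v_j|\le C\mu^{j-n}$ and $|r_j|\le C\mu^{2(j-n)}$.
Since $|w|\le C\hbar^{1/3+\varepsilon}$, the three estimates of Lemma \ref{LINEAR} give
\[
|w_j-v_j|\le C\big(\hbar^{2/3+\varepsilon}\mu^j+\hbar^{2/3-\varepsilon}\nu^j
+\hbar^{1/3+\varepsilon}\mu^{j/2}\big).
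\]
Now $\hbar^{2/3}\le C\mu^{-n}$ and $(\nu/\mu)^n\le C\hbar^{2\varepsilon}$, while
$\nu^{j-n}\le\mu^{(j-n)/2}$. Therefore
\begin{equation}\label{CLOSE}
|w_j-v_j|\le C\hbar^\varepsilon\mu^{(j-n)/2}.
\end{equation}

We show that $p_j=q_j+w_j+r_j$ is an approximate orbit of $F$. Define
\[
G(q,w,r)=F(q+w+r)-F(q)-dF(q)w .
\]
On bounded sets, $\partial_qG=O(|w|^2+|r|)$ and $\partial_wG=O(|w|+|r|)$. By
\eqref{POINCARE}, $r_{j+1}=G(z_0,v_j,r_j)$. Hence
$F(p_j)-p_{j+1}=G(q_j,w_j,r_j)-G(z_0,v_j,r_j)$, and so
\begin{align*}
|F(p_j)-p_{j+1}|&\le C|q_j-z_0|\big(|v_j|^2+|r_j|\big)
+C|w_j-v_j|\big(|w_j-v_j|+|v_j|+|r_j|\big)\\
&\le C\hbar^\varepsilon\mu^{j-n}.
\end{align*}

Finally put $e_j=\mu^{n-j}|F^j(z)-p_j|$. Then $e_0=\mu^n|r_0|\le C\mu^{-n}$. Since
$\|dF(p)\|\le\mu+C|p-z_0|$,
\[
e_{j+1}\le\big(1+C|p_j-z_0|+C\mu^{j-n}e_j\big)e_j+C\hbar^\varepsilon .
\]
The sums $\sum_{j\le n}|p_j-z_0|$ and $\sum_{j\le n}\mu^{j-n}$ are bounded. As long
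as $e_j\le1$, Gronwall's inequality gives $e_{j+1}\le Cn\hbar^\varepsilon$. This tends
to zero because $n=O(|\log\hbar|)$, so the bound persists up to $j=n$. Thus
$F^n(z)-p_n\to0$. On the other hand,
$p_n-\gamma^+(v_n)=(q_n-z_0)+(w_n-v_n)\to0$ by \eqref{CLOSE}.
\end{proof}

By \eqref{WIGNER} and dominated convergence, Proposition \ref{TRANSPORT} yields, for
every $b\in C_0^\infty(\R^{2d})$, the Airy asymptotics
\begin{equation}\label{AIRYLAW}
\langle\Op(b\circ F^n)\psi_\hbar,\psi_\hbar\rangle
=\int_{\R^k}b\big(\gamma^+(\tau\Pi P)\big)\,m(P)\,dP+o(1).
\end{equation}

\subsection{Completion of the proof of Theorem \ref{BREAK}}
Choose $\rho>0$ so that $P\mapsto\gamma^+(\Pi P)$ embeds the ball $|P|\le\rho$ in the
prescribed neighborhood of $z_0$. Next choose $\tau_0>0$, and then $\eta>0$, so small
that
\[
\int_{|P|>\rho/(\mu\tau_0)}|m|\,dP+\int_{0<P_1<\eta/\tau_0}|m|\,dP<0.005 .
\]
There is $b\in C_0^\infty$, supported in that neighborhood and with $0\le b\le1$,
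such that for $|P|\le\rho$,
\[
b(\gamma^+(\Pi P))=1\ \text{ if }P_1\ge\eta,\qquad
b(\gamma^+(\Pi P))=0\ \text{ if }P_1\le0 .
\]
For small $\hbar$ let $n$ be the integer with
$\tau=\mu^n\hbar^{2/3}\in[\tau_0,\mu\tau_0)$. The integral in \eqref{AIRYLAW} differs
from $\int_{P_1>0}m$ by less than $0.005$. By Lemma \ref{NEG} it is less than
$-0.265$. In view of \eqref{REDUCE}, the theorem holds with $a=b\circ\Phi_{t_0}$ and
\[
t_\hbar=t_0+nN=\frac2{3\kappa}|\log\hbar|+O(1).\qed
\]

\section{Proof of Theorem \ref{MAIN}}\label{FINAL}

For (i), let $a\in C_0^\infty(\Omega)$ and $0<c<2/(3\lambda(\Omega))$. Choose a compact
invariant set $K\subset\Omega$ containing $\supp a$, and choose
$\Lambda>\lambda(\Omega)$ with $3\Lambda c<2$. Theorem \ref{EGOROV} gives
$\ecal_\hbar(a,t)\le C\hbar^{2-3\Lambda c}$ for $0\le t\le c|\log\hbar|$. This proves (i).

If Theorem \ref{BREAK} applies at a point $z_0\in\Omega$, then
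$c(\Omega)\le2/(3\kappa)$. To prove (ii) and (iii) we must verify its curvature
hypothesis. We use the fact that the manifold $W$ is then \emph{bounded}. Indeed,
some neighborhood of $z_0$ lies in a compact $\Phi_1$-invariant set. In both cases
below $N$ is an integer, and every point of $W$ enters this neighborhood under
iteration of $\Phi_N^{-1}$.

\subsection{Equilibria}
Under the hypotheses of (iii), the eigenvalues of the linearized vector field at
$z_0=(x_0,0)$ are $\pm\sqrt{-v_i}$, where the $v_i$ are the eigenvalues of
$V''(x_0)$. The nonzero ones are semisimple. Hence $e^\kappa$ is a dominant
multiplier of $d\Phi_1(z_0)$. By the uniqueness in \eqref{POINCARE}, the
parametrization $\gamma^+$ of $W$ satisfies
$\Phi_t(\gamma^+(v))=\gamma^+(e^{\kappa t}v)$. So $W$ contains a nonconstant bounded
trajectory $z(t)=(x(t),\xi(t))$, $t\in\R$. Along it,
\begin{equation}\label{VIRIAL}
\omega(\dot z,\ddot z)=|\nabla V|^2+V''(\xi,\xi)
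=\frac{d^2}{dt^2}V(x(t))+2|\nabla V(x(t))|^2 .
\end{equation}
Suppose that this vanishes identically. Then $V(x(t))$ is a bounded concave
function on $\R$, so it is constant. By \eqref{VIRIAL}, $\nabla V(x(t))=0$ for all
$t$. Thus $\xi$ is constant, and it vanishes because $x(t)$ is bounded. This is a
contradiction. So $W$ is curved, and (iii) follows.

\subsection{Periodic orbits in one dimension}
Let $d=1$ and let $H$ have the form \eqref{SCH}. Let $z_0\in\Omega$ be a hyperbolic
periodic point of $\Phi_1$, of period $N$. Doubling $N$ if necessary, we may assume
that $L=d\Phi_N(z_0)$ has eigenvalues $\mu^{\pm1}$ with $\mu>1$.

\begin{lem}\label{ALWAYS}
The curve $\Phi_{t_0}(W)$ is curved for some $t_0\ge0$.
\end{lem}

\begin{proof}
Parametrize $W$ by $\gamma:\R\to\R^2$ with $\Phi_N(\gamma(s))=\gamma(\mu s)$, and
write $\Phi_t(\gamma(s))=(x(t,s),\xi(t,s))$. If the lemma fails, then Lemma
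\ref{CUBIC} gives $V'''(t,x)\,x_s^3=0$ for all $t\ge0$ and all $s$, where primes on
$V$ denote $x$-derivatives. Consequently
\[
\partial_s\big[V''(t,x(t,s))\big]=V'''(t,x)\,x_s=0 .
\]
The linearized equations are therefore the same along all trajectories issuing from
$W$, and $d\Phi_N(\gamma(s))=L$ for every $s$. Differentiating the functional
equation of $\gamma$ and iterating, we obtain
\[
\gamma'(s)=(\mu^{-1}L)^n\,\gamma'(\mu^{-n}s).
\]
As $n\to\infty$, the matrices $(\mu^{-1}L)^n$ converge to the spectral projection onto
$\R\gamma'(0)$. So $\gamma'(s)=\gamma'(0)\neq0$ for all $s$, and $W$ is a full straight
line. This is impossible because $W$ is bounded.
\end{proof}

\subsection{Completion of the proof of Theorem \ref{MAIN}}
It remains to prove (ii). If $\lambda(\Omega)=0$, it follows from (i). Otherwise let
$K\subset\Omega$ be compact and invariant, with $\lambda(K)>0$. We use two results
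from ergodic theory.

First, $\lambda(K)$ is the maximum of the top Lyapunov exponents of the ergodic
$\Phi_1$-invariant probability measures on $K$ \cite{Sc}. As $\Phi_1$ preserves area,
a maximizing measure has exponents $\pm\lambda(K)$.

Second, let an ergodic measure for a smooth diffeomorphism of a compact surface have
one positive and one negative exponent. Then every neighborhood of its support
contains hyperbolic periodic orbits with exponents arbitrarily close to those of the
measure. This is Katok's approximation theorem \cite{Ka}; see \cite{ACW} for the
statement about exponents.

To apply it, choose a compact invariant neighborhood $K'\subset\Omega$ of $K$.
Multiply $H$ by a compactly supported cutoff which equals $1$ on a neighborhood of
all trajectories issuing from $K'$. The new time-one map extends to the sphere and
agrees with $\Phi_1$ near $K'$. We obtain hyperbolic periodic points of $\Phi_1$ in
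$K'$ whose rates $\kappa$ are arbitrarily close to $\lambda(K)$. By Lemma
\ref{ALWAYS} and Theorem \ref{BREAK}, $c(\Omega)\le2/(3\lambda(K))$. Taking the
supremum of $\lambda(K)$ over $K$ and using (i), we obtain (ii).\qed

\section{Example: the double well}\label{EXAMPLE}

We close by computing the quantities above for $H=\frac12\xi^2+V(x)$, where
\[
V(x)=-\tfrac12x^2+\tfrac14x^4\qquad\text{for }|x|\le3 .
\]
Extend $V$ so that \eqref{SUBQ} holds and $V>1$ for $|x|\ge3$. Let $\Omega=\{H<1\}$.
Every ergodic measure in $\Omega$ is carried by a closed orbit or an equilibrium. The
closed orbits and the two minima have exponent zero, and the origin has exponent $1$.
So $\lambda(\Omega)=1$.

The unstable manifold of the origin is the figure eight
\[
\gamma(s)=2\sqrt2\,\Big(\frac{s}{1+s^2},\ \frac{s(1-s^2)}{(1+s^2)^2}\Big),\qquad
\Phi_t(\gamma(s))=\gamma(e^ts).
\]
On it $\xi^2=x^2-\frac12x^4$, and \eqref{VIRIAL} becomes
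\[
\omega(\dot z,\ddot z)=(x^3-x)^2+(3x^2-1)\big(x^2-\tfrac12x^4\big)=\tfrac12x^4(3-x^2).
\]
This is positive for $0<|x|\le\sqrt2$. Thus $W$ is curved at every point other than
the origin, even though $V'''(0)=0$.

For every $a\in C_0^\infty(\Omega)$ and every $c<\frac23$, Theorem \ref{EGOROV} gives
\[
\sup_{0\le t\le c|\log\hbar|}\ecal_\hbar(a,t)=O(\hbar^{2-3c-\epsilon})
\qquad\text{for all }\epsilon>0 .
\]
By Theorem \ref{BREAK}, there is an observable $0\le a\le1$, supported near the top of
the barrier, for which the error is at least $\frac14$ at a time
$\frac23|\log\hbar|+O(1)$.

For the potential $V(x_1)+\frac12(x_2^2+\dots+x_d^2)$ on $\R^d$, the flow is the
product of the flow above with rotations. So $\lambda(\{H<1\})=1$ again, and Theorem
\ref{MAIN}(iii) gives $c(\{H<1\})=\frac23$. The constant in Theorem \ref{MAIN}(i)
therefore cannot be improved in any dimension.

\end{document}
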